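\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\md}{\mathrm{d}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Ap\'ery numbers and the irrationality\\ of a critical $L$-value of weight 4}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be the newform of weight 4 and level 6. In 1987, Beukers showed that at least one of two explicit numbers is irrational, the first being $L(f,2)/\pi^2$. We prove that $L(f,2)/\pi^2$ is irrational. More precisely, we show that $\pi^2$, $L(f,2)$ and an associated quasi-period are linearly independent over $\mathbb{Q}$. This appears to be the first irrationality result for an individual critical $L$-value, normalized by a specified power of $\pi$, of a newform of weight greater than 2 without complex multiplication.
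\end{abstract}

\section{Introduction}

For integers $j\ge0$, let
\[
A(j)=\sum_{k=0}^j\binom jk^2\binom{j+k}k^2
\]
be the numbers with which Ap\'ery \cite{apery} proved that $\zeta(3)$ is irrational. They are also related to cusp forms. Recall that the \emph{critical $L$-values} of a cusp form $f$ of weight $k$ are $L(f,1),\ldots,L(f,k-1)$. Zagier \cite{zagier} (see also \cite{rwz}) evaluated the natural interpolation of $A(j)$ as
\begin{equation}\label{eq:zagier}
A(-\tfrac12)=\frac{16}{\pi^2}\,L\bigl(\eta(2\tau)^4\eta(4\tau)^4,2\bigr),
\end{equation}
where $\eta$ is the Dedekind eta function. Osburn and Straub \cite{os} found evaluations of this kind for Zagier's six sporadic sequences and for a family of Brown's cellular integrals. Since these sequences come from the search for irrationality proofs, one would like to know whether the resulting $L$-values are irrational.

The forms in the evaluations of \cite{os} have complex multiplication. Their critical values are expressed by $\pi$ and an elliptic period, so that Chudnovsky's theorem \cite{chud} applies. In weight 2, there is the transcendence theory of abelian integrals, which begins with Schneider \cite{schneider}. Neither tool is available for a form of higher weight without complex multiplication. The closest result in that setting is due to Beukers \cite[Theorem~2]{beukers} and concerns the newform
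\begin{equation}\label{eq:f}
f(\tau)=\eta(\tau)^2\eta(2\tau)^2\eta(3\tau)^2\eta(6\tau)^2\in S_4(\Gamma_0(6)).
\end{equation}
Using the modular parametrization of the Ap\'ery numbers, he showed that at least one of
\begin{equation}\label{eq:beukers}
\frac{L(f,2)}{\pi^2},\qquad L(f,3)+\kappa\,\zeta(3)\frac{L(f,2)}{\pi^2}
\end{equation}
is irrational, where $\kappa$ is an explicit rational number. Recently, Au \cite{au} constructed small linear forms in the periods and quasi-periods of $f$, which satisfy a recurrence of order four. A period always occurs in them together with a quasi-period, and so Ap\'ery's criterion does not single out either number.

In this paper, we prove that
\[
L(f,2)/\pi^2=0.0516\ldots
\]
is irrational. This is part of a linear independence result, Theorem~\ref{thm:main}, which we state in Section~\ref{sec:level6}. We show there that a linear relation would produce a sequence of nonzero rational determinants. In Section~\ref{sec:hecke}, we bound these from above by means of a Hecke group of infinite covolume. In Section~\ref{sec:cong}, congruences of Lucas type give an incompatible lower bound. Section~\ref{sec:outlook} lists some questions which remain open.

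The proof starts from Beukers' Eichler integrals. Its general plan is that of the arithmetic holonomy bounds of Calegari, Dimitrov and Tang \cite{cdt}, which build on \cite{bost,bc}. We enlarge the supply of functions by integration, as is done in \cite{cdt} and, with repeated integrations, by Fischler and Rivoal \cite{fr}. Determinants, and the primes dividing them, are also central to Zudilin's approach \cite{zudilin} and to the recent work on $\zeta(5)$ and Catalan's constant \cite{fauzan,catalan}.

Two further ingredients are needed here. Firstly, we make no assumption on the second number in \eqref{eq:beukers}. Instead, we impose vanishing conditions on two power series at once, which removes that number from the determinant but halves the order of vanishing. Secondly, we compensate for this loss by showing that the rows of the determinant are highly dependent modulo prime powers.

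\section{The newform of level 6}\label{sec:level6}

\subsection{The linear independence result}

Let $q=e^{2\pi i\tau}$, with $\tau$ in the upper half-plane $\mathbb{H}$, and put
\[
x(\tau)=\frac{\eta(\tau)^{12}\eta(6\tau)^{12}}{\eta(2\tau)^{12}\eta(3\tau)^{12}},\qquad
y(\tau)=\frac{\eta(2\tau)^7\eta(3\tau)^7}{\eta(\tau)^5\eta(6\tau)^5}.
\]
These have weights 0 and 2 on $\Gamma_0(6)$, and $y=\sum_{j\ge0}A(j)x^j$ for small $q$ \cite{beukers,beukers2}. With $W\tau=-1/(6\tau)$, we have $x(W\tau)=x(\tau)$ and $y(W\tau)=-6\tau^2y(\tau)$. Consider the weight 4 forms
\[
f_1=xy^2=f,\qquad f_2=x^2y^2,\qquad f_3=x^3y^2 .
\]
Each linear combination $\xi$ of these satisfies $\xi(W\tau)=36\tau^4\xi(\tau)$ and decays exponentially at both ends of the imaginary axis. We may therefore define
\[
L(\xi,s)=\frac{(2\pi)^s}{(s-1)!}\int_0^\infty \xi(it)\,t^{s-1}\,\md t,\qquad s=1,2,3.
\]
For $f_1$ and $f_2$, these are the usual $L$-values. The form $f_3$ has poles at the cusps $1/2$ and $1/3$, and $L(f_3,2)$ plays the role of a quasi-period of $f$.

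\begin{theorem}\label{thm:main}
The numbers $\pi^2$, $L(f,2)$ and $L(f_3,2)$ are linearly independent over $\mathbb{Q}$. In particular, $L(f,2)/\pi^2$ is irrational.
\end{theorem}

Let $I_0$ and $K_0$ be the modified Bessel functions. Zhou \cite{zhou} proved Broadhurst's conjectures \cite{broadhurst} that
\[
\int_0^\infty I_0(t)K_0(t)^5\,t\,\md t=\frac{\pi^2}2L(f,2),\qquad
\int_0^\infty I_0(t)^3K_0(t)^3\,t\,\md t=\frac32L(f,2).
\]
Up to a factor 16, the first of these is the on-shell sunrise integral with four loops in two dimensions. We thus obtain the following.

\begin{corollary}
The two numbers
\[
\frac1{\pi^4}\int_0^\infty I_0(t)K_0(t)^5\,t\,\md t,\qquad
\frac1{\pi^2}\int_0^\infty I_0(t)^3K_0(t)^3\,t\,\md t
\]
are irrational.
\end{corollary}

\subsection{A recurrence of order four}

Write
\[
D=q\frac{\md}{\md q},\qquad \theta=x\frac{\md}{\md x},\qquad h=\frac{Dx}{x},\qquad \Delta=1-34x+x^2,
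\]
so that $D=h\theta$. Let $E_2$ and $E_4$ be the Eisenstein series with constant term 1. We use the following identities between holomorphic modular forms on $\Gamma_0(6)$, each of which is verified by comparing coefficients up to $q^4$:
\begin{align}
h^2&=\Delta y^2,\label{eq:h}\\
24\,y&=-5E_2(\tau)+2E_2(2\tau)-3E_2(3\tau)+30E_2(6\tau),\label{eq:y}\\
24\,xy&=-E_2(\tau)+10E_2(2\tau)-15E_2(3\tau)+6E_2(6\tau),\label{eq:xy}\\
240(13f_1-5f_2)&=13E_4(\tau)-148E_4(2\tau)-333E_4(3\tau)+468E_4(6\tau).\label{eq:eis}
\end{align}
By \eqref{eq:eis},
\[
13L(f_1,2)-5L(f_2,2)=-48\,\zeta(2)\zeta(-1)=\tfrac23\pi^2 .
\]
Hence, if Theorem~\ref{thm:main} is false, there are integers $\lambda_1,\lambda_2,\lambda_3$, not all zero, such that
\begin{equation}\label{eq:hyp}
L(\xi,2)=0,\qquad \xi=\lambda_1f_1+\lambda_2f_2+\lambda_3f_3 .
\end{equation}
\emph{We assume \eqref{eq:hyp} until the end of Section~\ref{sec:cong}.} All constants may depend on $\xi$.

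Write $\xi=\sum_{j\ge1}\xi_jq^j$ and let $F=\sum_{j\ge1}\xi_jj^{-3}q^j$ be its Eichler integral. Define
\[
a=\frac{y}{\sqrt\Delta}=\frac{y^2}{h}=\sum_{j\ge0}a_jx^j=1+22x+591x^2+\cdots,\qquad
b=aF=\sum_{j\ge1}b_jx^j .
\]
Since $q$ and $\Delta^{-1/2}$ lie in $\mathbb{Z}[[x]]$, we have
\begin{equation}\label{eq:den}
a_j\in\mathbb{Z},\qquad \operatorname{lcm}(1,\ldots,j)^3\,b_j\in\mathbb{Z}.
\end{equation}
Let $\Gamma$ be the group generated by $W$ and $T\colon\tau\mapsto\tau+1$. The next lemma is the mechanism of \cite{beukers}, and it is the only place where the vanishing of $L(\xi,2)$ is used.

\begin{lemma}\label{lem:inv}
Let $c=L(\xi,3)$. The meromorphic function $w=b-ca$ on $\mathbb{H}$ is $\Gamma$-invariant.
\end{lemma}

\begin{proof}
Invariance under $T$ is clear. By Bol's identity, $F(\tau)-6\tau^2F(W\tau)$ is a polynomial of degree at most 2. We have
\[
F(it)=\frac{(2\pi)^3}2\int_t^\infty\xi(is)(s-t)^2\,\md s,\qquad
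\int_0^\infty\xi(is)\,\md s=6\int_0^\infty\xi(is)s^2\,\md s .
\]
Letting $t\to0$, we find that the polynomial is $c(1-6\tau^2)+2\pi i\tau L(\xi,2)$. By \eqref{eq:hyp}, this gives $F(\tau)-c=6\tau^2(F(W\tau)-c)$. The claim follows because $a(W\tau)=6\tau^2a(\tau)$.
\end{proof}

Ap\'ery's operator
\[
\mathcal{A}=\theta^3-x(2\theta+1)(17\theta^2+17\theta+5)+x^2(\theta+1)^3
\]
has leading coefficient $\Delta$ and solutions $y,\tau y,\tau^2y$. Thus $\mathcal{A}(yG)=\Delta yh^{-3}D^3G$ for any function $G$. Put $\mathcal{L}=\sqrt\Delta\circ\mathcal{A}\circ\sqrt\Delta$. By \eqref{eq:h}, $\mathcal{L}(aG)=y^{-2}D^3G$, and so
\begin{equation}\label{eq:ode}
\mathcal{L}a=0,\qquad \mathcal{L}b=\lambda_1x+\lambda_2x^2+\lambda_3x^3 .
\end{equation}
On expanding $\mathcal{L}$, one finds that the coefficient of $x^j$ in $\mathcal{L}\sum u_jx^j$ is
\begin{equation}\label{eq:rec}
\sum_{l=0}^4\varphi_l(j-\tfrac l2)\,u_{j-l},
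\end{equation}
where $u_j=0$ for $j<0$ and
\[
\varphi_0(z)=\varphi_4(z)=z^3,\quad \varphi_1(z)=\varphi_3(z)=-68z^3-27z,\quad \varphi_2(z)=1158z^3+54z .
\]
In particular, $u_j$ has coefficient $j^3$ in \eqref{eq:rec}, and $u_{j-4}$ has coefficient $(j-2)^3$.

The operator $\mathcal{L}$ is Fuchsian, with exponents $-\frac12,0,\frac12$ at both roots of $\Delta$. Its solution space $\mathcal{V}$ is spanned by $a,\tau a,\tau^2a$. The monodromy on $\mathcal{V}$ is irreducible, since $\Gamma_0(6)$ acts through the symmetric square.

\subsection{The determinants}

Let $\mathcal{I}$ be the set of the 35 pairs
\[
(0,0),\ (0,1),\ (0,2)\qquad\text{and}\qquad(l,-k)\quad\text{with } 0\le l\le3,\ 1\le k\le8 .
\]
For a power series $u=\sum u_jx^j$ and $\iota=(l,e)\in\mathcal{I}$, set
\[
u^{\iota}=\sum_{j\ge1}j^e\,u_{j-l}\,x^j .
\]

\begin{lemma}\label{lem:indep}
Let $u$ be a nontrivial $\mathbb{C}$-linear combination of $a$ and $b$. Then $1$ and the 35 series $u^\iota$ are linearly independent over $\mathbb{C}(x)$.
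\end{lemma}

\begin{proof}
Note that $u\neq0$. We first claim that a differential operator $M\in\mathbb{C}[x][\theta]$ for which $Mu$ is a polynomial annihilates $\mathcal{V}$. Indeed, $M$ annihilates the differences between branches of $u$, and these span a monodromy-invariant subspace of $\mathcal{V}$. If this subspace were zero, $u$ would be rational. It would then be a polynomial, by \eqref{eq:ode} and the exponents at the roots of $\Delta$. But $\mathcal{L}$ raises the degree of a nonzero polynomial by 4, contrary to \eqref{eq:ode}. This proves the claim.

Next, consider sequences in $j$, identifying those which agree for large $j$. We show that $u_j,u_{j-1},u_{j-2},u_{j-3}$ are linearly independent over $\mathbb{C}(j)$. A relation would give an operator $M\ne0$ as above, of some order $r$, whose coefficients have degree at most 3 in $x$. At one of the roots of $\Delta$, its leading coefficient vanishes to order at most 1. So $M$ has at least $r-1$ independent holomorphic solutions there. This is impossible, since the exponents $\pm\frac12$ give a plane in $\mathcal{V}$ with no nonzero holomorphic element.

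Now suppose that $\sum_{i,l,e}c_{i,l,e}\,x^iu^{(l,e)}$ is a polynomial. Then, for large $j$,
\[
\sum_{i,l,e}c_{i,l,e}\,(j-i)^e\,u_{j-i-l}=0 .
\]
Fix $i$, and use \eqref{eq:rec} to express every shift of $u_j$ in terms of $u_{j-i},\ldots,u_{j-i-3}$. This only requires division by $(j-i+s)^3$ with $s\ge1$ or $s\le-2$, so the coefficients are regular at $j=i$. The polar parts at $j=i$ therefore give $c_{i,l,e}=0$ for all $e<0$. The remaining terms define an operator of order at most 2 which annihilates $\mathcal{V}$, and hence they vanish as well.
\end{proof}

Let $d$ be a large integer, and put
\[
n=\tfrac{37}2 .
\]
Let $\mathcal{P}_d$ be the space of vectors $P=(P_a,P_b,(P_\iota)_{\iota\in\mathcal{I}})$ of 37 polynomials, each in the complex span of $x,x^2,\ldots,x^{d-1}$. To $P$ we attach the two series
\[
R_a=P_a+\sum_{\iota}P_\iota\,a^\iota,\qquad R_b=P_b+\sum_\iota P_\iota\,b^\iota .
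\]
The following is a version of Shidlovsky's lemma (compare \cite{bb}).

\begin{lemma}\label{lem:zero}
There is a constant $C$, independent of $d$, such that every nonzero $P\in\mathcal{P}_d$ satisfies $\min(\ord_xR_a,\ord_xR_b)\le nd+C$.
\end{lemma}

\begin{proof}
This is clear if all $P_\iota$ vanish. Otherwise, $R_a$ and $R_b$ are linearly independent over $\mathbb{C}$ by Lemma~\ref{lem:indep}. By \eqref{eq:ode}, the vectors $(1,0,(a^\iota))$ and $(0,1,(b^\iota))$ solve one and the same first order system of size 37. This system is singular only at $0$, $\infty$ and the roots of $\Delta$, and its solutions $Y$ have moderate growth there.

Extend $R_a,R_b$ to a basis of the space of all functions $P\cdot Y$, and let $\omega$ be the Wronskian of this basis with respect to $\theta$. Monodromy multiplies $\omega$ by constants, so $\md\omega/\omega$ is a rational differential with simple poles. For a constant $C'$ depending only on the system, the real parts of its residues are at least $\ord_xR_a+\ord_xR_b-C'$ at $0$, at least $-37d-C'$ at $\infty$, at least $-C'$ at the roots of $\Delta$, and at least 0 elsewhere. Since the residues sum to zero, $\ord_xR_a+\ord_xR_b\le37d+4C'$.
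\end{proof}

Put $J=nd+C$. For $u\in\{a,b\}$, let $\ell_{j,u}(P)$ be the coefficient of $x^j$ in $R_u$. Go through the linear forms
\begin{equation}\label{eq:list}
\ell_{1,a},\ \ell_{1,b},\ \ell_{2,a},\ \ell_{2,b},\ \ldots
\end{equation}
in this order, and keep those which are not in the span of their predecessors. By Lemma~\ref{lem:zero}, we keep exactly $37(d-1)$ forms, all with $j\le J$. Thus only $O(1)$ of the forms with $j\le J$ are discarded, and clearly none with $j<d$.

Let $\Omega_d$ be the determinant of the kept forms in the monomial basis of $\mathcal{P}_d$. By construction, $\Omega_d$ is a nonzero rational number.

\begin{proposition}\label{prop:upper}
For all large $d$, we have $\log|\Omega_d|<-997d^2$.
\end{proposition}

\begin{proposition}\label{prop:lower}
For all large $d$, we have $\log|\Omega_d|>-978d^2$.
\end{proposition}

These are proved in Sections~\ref{sec:hecke} and~\ref{sec:cong}.

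\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:upper} and~\ref{prop:lower} contradict each other. Hence \eqref{eq:hyp} is impossible.
\end{proof}

\begin{remark}
It matters that the recurrence \eqref{eq:rec} has order four. Ap\'ery's own approximations to $\zeta(3)$ come from a $\Gamma$-invariant function with the denominators \eqref{eq:den}. However, his recurrence has order two, so each integration contributes only two new functions. Reaching 35 functions then takes sixteen integrations rather than eight, and the denominators are much larger.
\end{remark}

\section{A Hecke group}\label{sec:hecke}

\subsection{A Schwarz lemma}

The group $\Gamma$ is conjugate to the Hecke group of width $\sqrt6>2$. It is the free product of $\langle T\rangle$ and $\langle W\rangle$, and it has the fundamental domain $\mathcal{F}\cap\mathbb{H}$, where
\[
\mathcal{F}=\{\tau\in\mathbb{C}:|\Re\tau|\le\tfrac12,\ |\tau|\ge1/\sqrt6\}.
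\]
Note that $\mathcal{F}$ meets the real axis in two intervals.

We describe two orbits of $\Gamma$. Call the points $W(z+k)$, for nonzero integers $k$, the \emph{children} of $z$. Let $\rho=(3-\sqrt3)/6$, so that $6\rho(1-\rho)=1$. If $|\Re z|\le\rho$, then the children of $z$ have absolute value at most $\rho$. Let $\mathcal{R}$ consist of $0$ and its descendants, and let $\mathcal{Z}$ consist of $\tau_1=i/\sqrt6$ and its descendants. Then $\mathcal{Z}$ represents $\Gamma\tau_1$ modulo $\mathbb{Z}$.

Likewise, the nontrivial cosets in $\langle T\rangle\backslash\Gamma$ correspond to the points $\gamma^{-1}\infty=r+k$ with $r\in\mathcal{R}$ and $k\in\mathbb{Z}$. For such a coset, $\gamma'(\tau)=m_r(\tau-r-k)^{-2}$, where
\[
m_0=\frac16,\qquad m_{W(r+k)}=\frac{m_r}{6(r+k)^2}\quad(k\neq0).
\]
Define
\[
\alpha=2\pi^2\sum_{r\in\mathcal{R}}m_r,\qquad \beta=2\pi\sum_{z\in\mathcal{Z}}\Im z .
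\]

\begin{lemma}\label{lem:const}
Both series converge. Moreover, $\alpha>7.43$ and $\beta<6.43$.
\end{lemma}

\begin{proof}
The even function
\[
\sigma(s)=\sum_{k\ne0}\frac1{6(s+k)^2}=\frac16\Bigl(\frac{\pi^2}{\sin^2\pi s}-\frac1{s^2}\Bigr)=\frac{\pi^2}{18}+\frac{\pi^4}{90}s^2+\cdots
\]
has nonnegative Taylor coefficients. So $\pi^2/18+s^2\le\sigma(s)\le\sigma(\rho)<0.601$ for real $|s|\le\rho$. In both series, each generation therefore contributes at most $0.601$ times as much as the previous one. This proves convergence, as well as
\[
\beta\le\frac{2\pi}{0.399\sqrt6}<6.43 .
\]
Let $M_\nu$ be the sum of $m_r$ over generation $\nu$, with $M_0=1/6$ and $M_{-1}=0$. The two children $r'=W(r\pm1)$ of a point $r$ satisfy
\[
\sum m_{r'}r'^2=\frac{m_r}{216}\bigl((1+r)^{-4}+(1-r)^{-4}\bigr)\ge\frac{m_r}{108}.
\]
Hence $M_{\nu+1}\ge\frac{\pi^2}{18}M_\nu+\frac1{108}M_{\nu-1}$. Summing over $\nu$, we obtain
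\[
\alpha\ge\frac{\pi^2}3\Bigl(1-\frac{\pi^2}{18}-\frac1{108}\Bigr)^{-1}>7.43.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:schwarz}
There is an absolute constant $\varepsilon>0$ with the following property. Let $t>0$, let $\Phi=\phi q^j+O(q^{j+1})$ be holomorphic for $|q|<1$, and suppose that $(\Im\tau)^d|\Phi(\tau)|\le K$ whenever $\Im\tau\ge\varepsilon t$. Then
\begin{equation}\label{eq:cauchy}
|\phi|\le K\,(2\pi/t)^d\,e^{jt}.
\end{equation}
If, in addition, $(\Im\tau)^d|\Phi(\tau)|$ is $\Gamma$-invariant, then
\begin{equation}\label{eq:schwarz}
|\phi|\le K\,(2\pi/t)^d\,e^{jt}\,e^{\beta d-\alpha j}.
\end{equation}
\end{lemma}

\begin{proof}
For $\varepsilon\le1/(2\pi)$, inequality \eqref{eq:cauchy} is Cauchy's estimate on $|q|=e^{-t}$. To prove \eqref{eq:schwarz}, consider
\[
\Theta(\tau)=\sum_{\gamma}\gamma'(\tau),\qquad S(\tau)=\sum_\gamma|\gamma'(\tau)|,\qquad
U(\tau)=\sum_{z\in\Gamma\tau_1}\log\Bigl|\frac{\tau-\bar z}{\tau-z}\Bigr|,
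\]
where $\gamma$ runs over $\langle T\rangle\backslash\Gamma$. Since $\rho<1/\sqrt6$, the first two series converge locally uniformly both on $\mathbb{H}$ and near $\mathcal{F}$. They tend to 1 as $\Im\tau\to\pm\infty$. The function $U$ is harmonic on $\mathbb{H}$ away from $\Gamma\tau_1$. It tends to 0 at the real points of $\mathcal{F}$, and to $\beta$ at $i\infty$. Furthermore, $\Theta\,\md\tau$, $S\,|\md\tau|$ and $U$ are $\Gamma$-invariant.

Glue the sides of $\mathcal{F}$ by $T$ and $W$, and add the points $\pm i\infty$. The result is a sphere, on which $\Theta\,\md\tau$ is a differential with exactly two poles, both simple. Such a differential has no zeros. It follows that the zeros of $\Theta$ in $\mathbb{H}$ are the elliptic points $\Gamma\tau_1$, and that they are simple. Thus
\[
\Lambda=\log|\Theta|+U
\]
is harmonic on $\mathbb{H}$. Since $\log S$ is subharmonic, $\Lambda-\log S$ is superharmonic. This difference is $\Gamma$-invariant, tends to 0 at the real points of $\mathcal{F}$, and tends to $\beta>0$ at $i\infty$. By the minimum principle,
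\begin{equation}\label{eq:reverse}
\Lambda\ge\log S .
\end{equation}

Next, put $G=2\pi(\Im\tau)S=2\pi\sum_\gamma\Im\gamma\tau$. This function is harmonic and $\Gamma$-invariant, and it vanishes at the real points of $\mathcal{F}$. As $\sum_k\Im\tau/|\tau-r-k|^2$ tends to $\pi$ at $i\infty$, we have $G-2\pi\Im\tau\to\alpha$ there. Consequently,
\[
\Psi=\log|\Phi|-d\Lambda+jG
\]
is a subharmonic function on the Riemann surface $(\Gamma\backslash\mathbb{H})\cup\{i\infty\}$, with
\[
\Psi(i\infty)=\log|\phi|-\beta d+\alpha j .
\]
The subset $\{G\ge t\}$ of this surface is compact and contains $i\infty$. Choose $\varepsilon$ such that $2\pi\varepsilon S\le1$ on $\mathcal{F}$. At a point of $\mathcal{F}$ with $G=t$, we then have $\Im\tau\ge\varepsilon t$, and so \eqref{eq:reverse} gives
\[
\Psi\le\log K-d\log\bigl((\Im\tau)S\bigr)+jt=\log K+d\log(2\pi/t)+jt .
\]
Now \eqref{eq:schwarz} follows from the maximum principle.
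\end{proof}

\begin{remark}
Inequality \eqref{eq:reverse} is of the same kind as Dyakonov's reverse Schwarz--Pick inequality for inner functions \cite{dyakonov}.
\end{remark}

\subsection{Proof of Proposition \ref{prop:upper}}

We first estimate the monomials. For $0<s\le1$, let
\[
\mu(s)=\frac{5\cdot2^{-s}}{2\pi es},\qquad\text{so that}\qquad\int_0^1\log\mu(s)\,\md s=\log\frac5{2\sqrt2\,\pi}.
\]

\begin{lemma}\label{lem:monomial}
Let $0<i<d$ and $s_i=2\min(i,d-i)/d$. Then $(\Im\tau)^d|x^iy^d|\le\mu(s_i)^d$ on $\mathbb{H}$.
\end{lemma}

\begin{proof}
For $z\in\mathbb{H}$, let $Y=Y(z)\ge\sqrt3/2$ be the largest imaginary part in the $\mathrm{SL}_2(\mathbb{Z})$-orbit of $z$. Then
\[
\bigl|(\Im z)E_2(z)-3/\pi\bigr|\le Y,\qquad (\Im z)^{1/4}|\eta(z)|\le1.005\,Y^{1/4}e^{-\pi Y/12}.
\]
Indeed, the left-hand sides are invariant, so we may assume that $\Im z=Y$. In that case, $|e^{2\pi iz}|<0.0044$ and $Y|E_2(z)-1|<0.1$, and both bounds follow.

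Put $Z=Y(\tau)+Y(2\tau)+Y(3\tau)+Y(6\tau)$. The terms $3/\pi$ cancel in \eqref{eq:y} and \eqref{eq:xy}, which gives
\[
(\Im\tau)\max(|y|,|xy|)\le\tfrac5{24}Z .
\]
From \eqref{eq:f} and the inequality of arithmetic and geometric means,
\[
(\Im\tau)\,|xy^2|^{1/2}\le\frac{1.005^4}{4\sqrt6}\,Ze^{-\pi Z/12}\le\tfrac5{48}Ze^{-\pi Z/12}.
\]
Thus, with $s=s_i$, we have $(\Im\tau)|x^iy^d|^{1/d}\le\frac5{24}2^{-s}Ze^{-\pi sZ/12}\le\mu(s)$.
\end{proof}

\begin{lemma}\label{lem:hol}
For $\iota\in\mathcal{I}$, the series $\Delta^3a^\iota$ and $\Delta^3w^\iota$ are holomorphic functions of $q$ for $|q|<1$. The functions $w^\iota$ are $\Gamma$-invariant.
\end{lemma}

\begin{proof}
Let $u$ be $a$ or $w$. Since $ha=y^2$ and $\Delta a=h$, both $hu$ and $\Delta u$ are holomorphic. The operator $\Delta\theta=hy^{-2}D$ preserves holomorphy. By induction, $\Delta^{e+1}\theta^eu$ is holomorphic for $e\ge0$. Together with Lemma~\ref{lem:inv}, this settles the three pairs $\iota=(0,e)$ with $e\geq0$.

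The series $u^{(l,-1)}$ is the primitive, vanishing at $q=0$, of $x^lu\,\md x/x$ if $l>0$ and of $(u-u_0)\,\md x/x$ if $l=0$. Similarly, $u^{(l,-k-1)}$ is the primitive of $u^{(l,-k)}\,\md x/x$. As $\md x/x=h\,\md q/q$, all of these are holomorphic. Finally, a primitive of a $W$-invariant holomorphic differential on $\mathbb{H}$ is $W$-invariant, because $W$ has a fixed point.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Give $\mathcal{P}_d$ the Hermitian norm for which the monomial basis is orthogonal and $x^i$, in each of the 37 positions, has length $\mu(s_i)^d$. Denote the kept forms, in order, by $\ell_1,\ell_2,\ldots$. Choose an orthonormal basis $P^{(1)},P^{(2)},\ldots$ such that $P^{(\nu)}$ is annihilated by $\ell_1,\ldots,\ell_{\nu-1}$. It is then annihilated by every form preceding $\ell_\nu$ in \eqref{eq:list}. The matrix of the kept forms in this basis is triangular, so
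\begin{equation}\label{eq:triang}
|\Omega_d|=\prod_\nu|\ell_\nu(P^{(\nu)})|\cdot\prod_{i=1}^{d-1}\mu(s_i)^{37d}.
\end{equation}
For $P=P^{(\nu)}$, consider
\[
\Phi_a=y^d\Delta^3R_a,\qquad
\Phi_b=y^d\Delta^3(R_b-cR_a)=y^d\Delta^3\Bigl(P_b-cP_a+\sum_\iota P_\iota w^\iota\Bigr).
\]
By Lemma~\ref{lem:hol}, both are holomorphic for $|q|<1$, and $(\Im\tau)^d|\Phi_b|$ is $\Gamma$-invariant. By Lemma~\ref{lem:monomial}, $(\Im\tau)^d|\Phi_a|$ and $(\Im\tau)^d|\Phi_b|$ are $O(d)$ on the fixed half-plane $\Im\tau\ge\varepsilon/19$.

If $\ell_\nu=\ell_{j,u}$, then
\[
\Phi_u=\ell_\nu(P)\,q^j+O(q^{j+1}).
\]
For $u=b$, this holds because $\ell_{j,a}$ precedes $\ell_{j,b}$, so that $c$ does not enter the leading coefficient. We apply Lemma~\ref{lem:schwarz} with $t=d/j$, which is at least $1/19$ for large $d$. It gives
\[
\log|\ell_\nu(P)|\le d\log\frac{2\pi ej}d+O(\log d)+
\begin{cases}0,&\text{if }u=a,\\ \beta d-\alpha j,&\text{if }u=b.\end{cases}
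\]
We insert this into \eqref{eq:triang}. Since all but $O(1)$ of the pairs $(j,u)$ with $j\le J$ occur,
\begin{align*}
\limsup_{d\to\infty}\frac{\log|\Omega_d|}{d^2}
&\le2n\log(2\pi n)+\beta n-\frac{\alpha n^2}2+2n\log\frac5{2\sqrt2\,\pi}\\
&=n\log\frac{25n^2}2+\beta n-\frac{\alpha n^2}2 .
\end{align*}
By Lemma~\ref{lem:const}, this is less than $154.7+119-1271.4=-997.7$.
\end{proof}

\section{Congruences}\label{sec:cong}

\subsection{The recurrence modulo prime powers}

Although \eqref{eq:rec} has order four, its solutions modulo $p^3$ depend on only two parameters between consecutive multiples of $p$. This is a reflection of Dwork's Frobenius structure, but it can be proved directly.

\begin{lemma}\label{lem:block}
Let $p\ge5$ be prime. There are power series $\psi_{r,\nu}\in\mathbb{Z}_p[[X]]$, for $1\le r\le p$ and $0\le\nu\le3$, with the following property. For $u\in\{a,p^3b\}$ and $1\le m<p$, there exist $z_0,z_1,z_2,z_3\in\mathbb{Z}_p$ such that $u_{mp}=z_0$ and, with $X=mp$,
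\begin{equation}\label{eq:block}
u_{mp-r}=X^3\psi_{r,0}(X)z_0+\psi_{r,1}(X)z_1+\psi_{r,2}(X)z_2+p^3\psi_{r,3}(X)z_3
\end{equation}
for $1\le r\le p$.
\end{lemma}

We stress that the $\psi_{r,\nu}$ do not depend on $(u,m)$, and the $z_\nu$ do not depend on $r$.

\begin{proof}
By \eqref{eq:den}, $u_j\in\mathbb{Z}_p$ for $j<p^2$. By \eqref{eq:ode}, the expression \eqref{eq:rec} vanishes for $j\ge4$, and it is divisible by $p^3$ for all $j$.

Solve these relations for $u_{j-4}$, successively for $j=X,X-1,\ldots,X-p+3$. Each time, the coefficient $(j-2)^3$ is a unit of $\mathbb{Z}_p[[X]]$. We obtain $u_{X-r}$ as a $\mathbb{Z}_p[[X]]$-linear combination of
\[
X^3u_X,\quad u_{X-1},\quad u_{X-2},\quad u_{X-3}.
\]
This is an equality for $r\le p$, and a congruence modulo $p^3$ for $r=p+1$. In the next relation, $j=X-p+2$, the coefficient of $u_{j-4}$ is divisible by $p^3$. That relation therefore reads
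\begin{equation}\label{eq:constraint}
\chi_1(X)u_{X-1}+\chi_2(X)u_{X-2}+\chi_3(X)u_{X-3}\equiv0\pmod{p^3},
\end{equation}
where the $\chi_\nu\in\mathbb{Z}_p[[X]]$ depend only on $p$. Suppose that some $\chi_\nu$ is a unit. We then write the left-hand side of \eqref{eq:constraint} as $p^3z_3$ and solve for $u_{X-\nu}$. Taking the other two terms $u_{X-\nu'}$ as $z_1,z_2$, we obtain \eqref{eq:block}.

It remains to exclude that $p$ divides all three $\chi_\nu(0)$. In that case, the expressions \eqref{eq:rec} for $2\le j\le p$, regarded as linear forms in indeterminates $u_i$, are linearly dependent over $\mathbb{F}_p$. Let $v_{p-j}$ be the coefficient of the $j$th form in a nontrivial relation, and put $v_i=0$ unless $0\le i\le p-2$. Since the $\varphi_l$ are odd, the coefficient of $u_{p-i}$ in this relation is $-\sum_l\varphi_l(i-\frac l2)v_{i-l}$. Hence $v=\sum v_ix^i$ is a nonzero polynomial over $\mathbb{F}_p$ with
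\[
\mathcal{L}v=0,\qquad\deg v\le p-2 .
\]
The order of a nonzero solution in $\mathbb{F}_p[[x]]$ is divisible by $p$. By successive subtraction, every such solution lies in $a\cdot\mathbb{F}_p[[x^p]]$. Gessel's congruences $A(mp+j)\equiv A(m)A(j)\pmod p$, for $0\le j<p$ \cite{gessel}, imply that
\[
a(x)\equiv Q(x)\,a(x^p)\pmod p,\qquad Q=\Delta^{(p-1)/2}\sum_{j=0}^{p-1}A(j)x^j .
\]
So $v/Q$ has derivative zero, and the orders of $v$ and $Q$ at any point are congruent modulo $p$.

The binomial sum for $A(j)$ shows that $A(p-1-j)\equiv A(j)\pmod p$. The two roots of $\Delta$ in $\overline{\mathbb{F}}_p$ are distinct and reciprocal. They therefore have the same multiplicity in $\sum_{j<p}A(j)x^j$, which is at most $(p-1)/2$. Thus the order of $Q$ at each root lies between $(p-1)/2$ and $p-1$. It follows that $v$ has order at least $(p-1)/2$ at both roots, which contradicts $\deg v\le p-2$.
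\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}

Write $t^+=\max(t,0)$. Suppose that a matrix over $\mathbb{Q}_p$ is, for each $s\in\mathbb{Z}$, entrywise congruent modulo $p^s\mathbb{Z}_p$ to a matrix of rank at most $r(s)$. Then any submatrix has at most $r(s)$ elementary divisors of valuation less than $s$. Hence each $k\times k$ minor has valuation at least
\begin{equation}\label{eq:smith}
\sum_{s\ge1}\bigl(k-r(s)\bigr)^+-\sum_{s\le0}r(s).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Expanding along the columns for $P_a$ and $P_b$ removes the rows with $j<d$. Up to sign, $\Omega_d$ is thus the determinant with entries
\begin{equation}\label{eq:entries}
(j-i)^e\,u_{j-i-l}.
\end{equation}
Its rows are the kept pairs $(j,u)$ with $d\le j\le J$, and its columns are the triples $(i,l,e)$ with $0<i<d$ and $(l,e)\in\mathcal{I}$. We estimate
\[
-\log|\Omega_d|=-\sum_pv_p(\Omega_d)\log p
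\]
from above. The denominators of the entries divide $\operatorname{lcm}(1,\ldots,\lfloor J\rfloor)^{11}$. So the primes $p\le d^{2/3}$ contribute at most $o(d^2)$, and the primes $p>J$ contribute at most 0.

Let $d^{2/3}<p\le J$. For large $d$, we have $J+p<p^2$, so that Lemma~\ref{lem:block} covers all indices which occur. Multiply each row $(j,b)$ with $j\ge p$ by $p^3$. We divide the rows into groups and bound the minors in each group. By Laplace expansion, these bounds add up to a bound for the determinant.

\emph{The rows $(j,b)$ with $j<p$.} These are $p$-integral, so their minors have nonnegative valuation. In all other rows, the entries are now \eqref{eq:entries} with $u\in\{a,p^3b\}$.

\emph{Residue classes without poles.} For each $g$ with $1\le g\le p-d-3$, we form a group from the remaining rows with $j\equiv-g\pmod p$. Write $j=X-g$, where $X=mp$. Then $j-i=X-g-i$ is a unit of $\mathbb{Z}_p[[X]]$, and \eqref{eq:block} applies with $r=g+i+l<p$. Modulo $p^s$, each column of the group is therefore a $\mathbb{Z}_p$-linear combination of the vectors
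\[
X^\nu z_1,\ X^\nu z_2\quad(0\le\nu<s),\qquad X^{\nu+3}z_0,\ p^3X^\nu z_3\quad(0\le\nu<s-3),
\]
whose components are indexed by the rows. In \eqref{eq:smith}, we may thus take $r(s)=2s^++2(s-3)^+$.

Suppose that the class contains $B\ge1$ integers in $[d,J]$. The first of them is less than $p$. So, if no form was discarded, the group has $2B-1$ rows. In that case, \eqref{eq:smith} equals $\kappa_1+\cdots+\kappa_{B-1}$, where
\[
\kappa_1=1,\qquad\kappa_2=3,\qquad\kappa_m=m+2\quad(m\ge3).
\]
Since $p>d$ here, $B$ is bounded, and the discarded forms change the total by $O(1)$. Altogether, these groups contribute a valuation of at least
\begin{equation}\label{eq:gain}
\sum_{m=1}^{10}\kappa_m\,\#\{j\le J:\ mp+d<j<(m+1)p\}-O(1).
\end{equation}

\emph{All other rows.} These form a single group. For fixed $i$, an entry in a column $(i,l,e)$ can fail to be $p$-integral only if $e<0$ and $j=i+mp$ with $m\ge1$. This concerns at most $2\lfloor(J-i)/p\rfloor$ rows. The entry is then $X^eu_{X-l}$, where $X=mp$ has valuation 1.

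Let $1\le k\le8$. By Lemma~\ref{lem:block}, the columns with this $i$ are congruent modulo $p^{1-k}\mathbb{Z}_p$ to linear combinations of the vectors
\[
X^{-\nu}z_0,\ X^{-\nu}z_1,\ X^{-\nu}z_2\quad(k\le\nu\le8),\qquad p^3X^{-\nu}z_3\quad(k+3\le\nu\le8),
\]
extended by zero to the other rows. The number of these vectors is $r_k=3(9-k)+(6-k)^+$, that is,
\[
(r_8,r_7,\ldots,r_1)=(3,6,9,13,17,21,25,29).
\]
By \eqref{eq:smith}, the minors in this group have valuation at least
\begin{equation}\label{eq:loss}
-\sum_{i=1}^{d-1}\sum_{k=1}^8\min\Bigl(r_k,\,2\Bigl\lfloor\frac{J-i}p\Bigr\rfloor\Bigr).
\end{equation}

\emph{Summation over the primes.} We use the prime number theorem in the form $\vartheta(t)=\sum_{p\le t}\log p\sim t$. The factors $p^3$ by which we multiplied the rows cost at most
\[
3\sum_{d\le j\le J}\vartheta(j)\sim\tfrac32(n^2-1)\,d^2=511.875\,d^2 .
\]
For \eqref{eq:loss}, note that $\min(r,2B)=\min(\lfloor r/2\rfloor,B)+\min(\lceil r/2\rceil,B)$ for integers $B$. With $H_r=1+\frac12+\cdots+\frac1r$, we also have
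\[
\sum_p\min(r,\lfloor t/p\rfloor)\log p=\sum_{m=1}^r\vartheta(t/m)\sim H_r\,t .
\]
Since $\sum_i(J-i)\sim18d^2$, the cost of \eqref{eq:loss} is at most
\[
18d^2\sum_{k=1}^8\bigl(H_{\lfloor r_k/2\rfloor}+H_{\lceil r_k/2\rceil}\bigr)
=18\,(H_3+16H_{15}-15)\,d^2<718.7\,d^2,
\]
up to $o(d^2)$. Finally, a given $j$ is counted in the $m$th term of \eqref{eq:gain} for the primes with $j/(m+1)<p<(j-d)/m$. The total gain from \eqref{eq:gain} is therefore asymptotic to
\[
d^2\sum_{m=1}^{10}\kappa_m\frac{(n-m-1)^2}{2m(m+1)}>252.6\,d^2;
\]
the ten terms are listed in Table~\ref{tbl:gain}. We conclude that
\[
\limsup_{d\to\infty}\frac{-\log|\Omega_d|}{d^2}\le511.875+718.7-252.6<978 .\qedhere
\]
\end{proof}

\begin{table}[h]
\[
{\small\arraycolsep=3pt\def\arraystretch{1.4}
\begin{array}{|c|c|c|c|c|c|c|c|c|c|c|}
\hline
m&1&2&3&4&5&6&7&8&9&10\\ \hline
\kappa_m&1&3&5&6&7&8&9&10&11&12\\ \hline
\text{term}&68.06&60.06&43.80&27.33&18.22&12.59&8.85&6.26&4.41&3.06\\ \hline
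\end{array}}
\]
\caption{\label{tbl:gain}The terms $\kappa_m(n-m-1)^2/(2m(m+1))$ for $n=37/2$, rounded down}
\end{table}

\section{Outlook}\label{sec:outlook}

Several questions remain. First, we have not proved that the number $A(-\frac12)$ in \eqref{eq:zagier} is irrational. The construction carries over to level 8, but the constant $\alpha$ for the Hecke group of width $\sqrt8$ is only about $4.2$, which is too small for our estimates.

Second, Theorem~\ref{thm:main} says nothing about $L(f,3)$ or about the second number in \eqref{eq:beukers}. A relation involving the latter again leads to a pair of rational solutions of \eqref{eq:rec}. In general, both of them then have denominators, whereas we relied on the integrality of $a$.

Third, the inequalities in Propositions~\ref{prop:upper} and~\ref{prop:lower} leave some room. We expect that a quantitative form of the argument gives a measure of linear independence.

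Finally, Lemma~\ref{lem:block} uses little beyond the outer coefficients and the symmetry of the recurrence, together with the Lucas congruences. Which other periods of Ap\'ery-like recurrences, in particular those attached to the sporadic sequences and cellular integrals in \cite{os}, can be shown to be irrational in this way?

\end{document}
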